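\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\hol}{Hol}
\DeclareMathOperator{\diag}{diag}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hp}{\mathbb H}
\newcommand{\RR}{\mathcal R}
\newcommand{\EE}{\mathcal E}
\newcommand{\Sys}{\mathcal S}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}
\title{The undecidability of $\mu$-synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

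\begin{abstract}
We prove that no algorithm solves the $\mu$-synthesis problem of robust control theory. This holds even when $\mu$ is the spectral radius, there are two control inputs and the matrices have a fixed size. We show that the optimal value cannot be approximated either: to any Diophantine equation we attach an instance whose value is $0$ if the equation is solvable and is at least $1$ otherwise. We also prove the undecidability of simultaneous stabilization for finitely many plants with one output, and of Hilbert's tenth problem, with coefficients in $\Z[z]$, for the ring of analytic functions on the unit disc.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper answers, in the negative, the question whether there is an algorithm for $\mu$-synthesis. If $E$ is a linear space of square matrices, the \emph{structured singular value} $\mu_E(A)$ is the reciprocal of the least norm of a matrix $X\in E$ such that $I-AX$ is singular, and is $0$ if there is no such $X$ \cite{Do}. Let $\D$ be the open unit disc and let $\RR$ be the ring of real rational functions with no pole in $\cD$. The \emph{$\mu$-synthesis problem} is to determine, for given matrices $T_1,T_2,T_3$ over $\RR$, whether there is a matrix $Q$ over $\RR$ such that
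\begin{equation}\label{musyn}
\mu_E\big(T_1(z)+T_2(z)Q(z)T_3(z)\big)<1\quad\text{for all }z\in\cD.
\end{equation}
This is the problem of designing a controller that tolerates structured uncertainty \cite{DuPa}. Every instance of it comes from a plant, namely $\left[\begin{smallmatrix}T_1&T_2\\T_3&0\end{smallmatrix}\right]$, whose stabilizing controllers are the matrices $Q$ over $\RR$. The degree of $Q$ is not restricted. The \emph{optimal value} of an instance is the infimum over $Q$ of the supremum over $z$ of the left hand side of \eqref{musyn}.

We take $E$ to consist of the scalar multiples of the identity. Then $\mu_E$ is the spectral radius $\rho$, and the uncertainty is a single complex gain.

Much work has gone into finding solvability criteria. For the spectral radius with finitely many interpolation conditions, Bercovici, Foias and Tannenbaum \cite{BFT} reduced the problem to a finite-dimensional search. Cases with $2\times2$ matrices have been studied through the symmetrised bidisc \cite{AY}, the tetrablock \cite{AWY}, the pentablock \cite{ALY} and the hexablock \cite{BPT}; see \cite{Ed} for recent progress on the last two. On the negative side, it is NP-hard to evaluate $\mu$ for suitable structures \cite{BYDM,TO}, and several design problems are NP-hard \cite{BT}. Evaluation of $\mu$ and design with controllers of bounded degree are nevertheless decidable, by Tarski's theorem.

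For controllers of unrestricted degree, the closest result is that of Blondel and Gevers \cite{BG}. They showed that the simultaneous stabilizability of three plants cannot be expressed by finitely many rational operations and sign tests. That leaves open the existence of an algorithm. As far as we know, this question has remained open both for simultaneous stabilization and for $\mu$-synthesis.

Our main results are the following three statements, which are proved in Section \ref{undec}.

\begin{theorem}\label{main}
There is an algorithm that converts a polynomial $P\in\Z[x_1,\dots,x_k]$ of degree at most $d$ into matrices $T_1,T_2,T_3$ over $\Q[z]$ with the following properties.
\begin{enumerate}
\item If $P$ has a zero in $\Z^k$, then there is a matrix $Q$ over $\RR$ such that $T_1+T_2QT_3$ is nilpotent at every point of $\cD$.
\item If $P$ has no zero in $\Z^k$, then for every analytic matrix function $Q$ on $\D$ we have $\rho(T_1+T_2QT_3)>1$ at some point of $\D$.
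\item $T_2$ is constant and has two columns, and the sizes of the matrices depend only on $k$ and $d$.
\end{enumerate}
Consequently $\mu$-synthesis is undecidable, already for the spectral radius and for matrices of a certain fixed size.
\end{theorem}

\begin{theorem}\label{simul}
There are integers $m,n$ such that no algorithm decides whether $m+1$ given proper plants, each with $n$ inputs, one output and coefficients in $\Q$, have a common stabilizing controller.
\end{theorem}

\begin{theorem}\label{h10}
Let $\mathcal A$ be a ring such that $\RR\subset\mathcal A\subset\hol(\D)$, for example $\hol(\D)$, $H^\infty$ or the disc algebra. No algorithm decides whether a given system of polynomial equations with coefficients in $\Z[z]$ has a solution in $\mathcal A$.
\end{theorem}

The strategy comes from the paper of Agler, Lykova and Young on the pentablock \cite[Sections 3, 12 and 13]{ALY}. They observe that $\mu_E(A)$ depends only on the coefficients of the polynomial $\det(I-AX)$. They therefore pass to a problem about a few scalar functions, and return to matrices by an analytic lifting, in which the entries that the scalar problem leaves free are chosen to satisfy a determinantal identity. Their aim is to make a given instance of $\mu$ tractable. We use the same two steps in the opposite direction: we start from a scalar problem and build an instance of $\mu$ that lies over it (Sections \ref{quot} and \ref{lift}).

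The scalar problem asks whether finitely many affine combinations of unknown analytic functions can all be free of zeros. Sections \ref{omit} to \ref{complete} show that it encodes Diophantine equations. Near equality in Harnack's inequality forces certain functions to resemble $e^{-ts}$, where $s=(1+z)/(1-z)$, and a condition at a non-real point then forces $t$ to be close to a multiple of $\pi$.

Several ingredients are borrowed. Extremal problems for omitted values were brought into stabilization by Blondel and Gevers \cite{BG}; see also Bergweiler and Eremenko \cite{BE}. Defining the integers by the period of the exponential function goes back to Richardson \cite{Ri}, and reading off an integer as a derivative at a point is in the spirit of Denef \cite{De}. Multiplication by chains of ratios is a classical device of projective geometry. For Hilbert's tenth problem over rings of functions see the survey \cite{PZ}.

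\section{A quotient of the spectral ball}\label{quot}

Fix $m\geq1$ and let
\[
N=12m,\qquad \delta_i=\frac{i}{24mN}\quad(0\leq i\leq 3m).
\]
The spectral radius of $A$ depends only on the polynomial $\det(I-\delta A)$. We retain $3m$ values of this polynomial, and define, for $A\in\C^{2N\times2N}$,
\[
\Phi(A)=\big(\det(I-\delta_iA)\big)_{i=1}^{3m}.
\]

\begin{lemma}\label{near1}
If $\rho(A)\leq1$ then every coordinate of $\Phi(A)$ is within $\frac12$ of $1$.
\end{lemma}
\begin{proof}
We have $\delta_i\leq1/(8N)$. On writing the determinant as a product over the eigenvalues of $A$ we find that
$|\det(I-\delta_iA)-1|\leq(1+\delta_i)^{2N}-1\leq e^{1/4}-1<\frac12$.
\end{proof}

Suppose now that we are given affine forms
\begin{equation}\label{forms}
\ell_j(q)=\alpha_j+\sum_{k=1}^n\beta_{jk}q_k\qquad(1\leq j\leq m)
\end{equation}
with coefficients in $\Q[z]$. We shall construct an instance of $\mu$-synthesis on which $\Phi$ detects the zeros of these forms. The unknown matrix is
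\[
Q=\begin{bmatrix}Q_1&\cdots&Q_n&C_1&\cdots&C_m&R_0&\cdots&R_{9m-1}\end{bmatrix},
\]
where the $Q_k$ and $C_j$ are columns of length $2$ and the $R_k$ are $2\times2$ blocks. Let $q_k$ be the first entry of $Q_k$, let $e_1,e_2$ be the standard basis of $\C^2$, and write
\[
B_j=\alpha_je_1+\sum_k\beta_{jk}Q_k=\begin{bmatrix}\ell_j(q)\\ \xi_j\end{bmatrix},
\qquad C_j=\begin{bmatrix}\eta_j\\y_j\end{bmatrix}.
\]
Define $2\times2$ matrices by $Z_0=I$ and, for $1\leq j\leq m$,
\[
Z_{3j-2}=\begin{bmatrix}B_j&C_j\end{bmatrix},\quad
Z_{3j-1}=\begin{bmatrix}e_1&e_2+B_j\end{bmatrix},\quad
Z_{3j}=\begin{bmatrix}e_1+C_j&e_2\end{bmatrix}.
\]
Let $\psi_0,\dots,\psi_{3m}$ be the Lagrange polynomials for the points $\delta_0,\dots,\delta_{3m}$, let $\omega(\delta)=\prod_{i=0}^{3m}(\delta-\delta_i)$, and let
\begin{equation}\label{defY}
Y(\delta)=\sum_{i=0}^{3m}\psi_i(\delta)Z_i+\omega(\delta)\sum_{k=0}^{9m-1}\delta^kR_k
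=I+\sum_{k=1}^NY_k\delta^k.
\end{equation}
Let $M(Q)$ be the block companion matrix
\[
M(Q)=\begin{bmatrix}-Y_1&-Y_2&\cdots&-Y_N\\ I&0&\cdots&0\\ &\ddots&\ddots&\vdots\\ 0&&I&0\end{bmatrix},
\]
so that
\begin{equation}\label{comp}
\det(I-\delta M(Q))=\det Y(\delta).
\end{equation}
Each column of each $Y_k$ is a fixed vector over $\Q[z]$ plus a $\Q[z]$-linear combination of the columns of $Q$. Hence
\begin{equation}\label{defT}
M(Q)=T_1+T_2QT_3,
\end{equation}
where $T_2$ consists of the first two columns of the identity matrix, and $T_1,T_3$ are matrices over $\Q[z]$ that can be computed from the forms \eqref{forms}.

\begin{proposition}\label{descent}
If $Q$ is analytic on $\D$ and $\rho(M(Q))\leq1$ throughout $\D$, then none of the functions $\ell_j(q)$ has a zero in $\D$.
\end{proposition}
\begin{proof}
Since $Y(\delta_i)=Z_i$, equation \eqref{comp} shows that the coordinates of $\Phi(M(Q))$ are
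\[
\ell_j(q)y_j-\xi_j\eta_j,\qquad1+\xi_j,\qquad1+\eta_j\qquad(1\leq j\leq m).
\]
By Lemma \ref{near1} we have $|\xi_j|\leq\frac12$, $|\eta_j|\leq\frac12$ and so $|\ell_j(q)y_j-1|\leq\frac34$.
\end{proof}

\section{Analytic lifting}\label{lift}

The blocks $R_k$ have no effect on $\Phi(M(Q))$. We can use them to lift any solution of the scalar problem to a nilpotent matrix function.

\begin{proposition}\label{lifting}
If $q\in\RR^n$ and every $\ell_j(q)$ is a unit of $\RR$, then there is a matrix $Q$ over $\RR$ such that $M(Q)$ is nilpotent at every point of $\cD$.
\end{proposition}
\begin{proof}
Write $\ell_j$ for $\ell_j(q)$ and take $Q_k=q_ke_1$ and $C_j=\ell_j^{-1}e_2$. Let
\[
U(x)=\begin{bmatrix}1&x\\0&1\end{bmatrix},\qquad V(x)=\begin{bmatrix}1&0\\x&1\end{bmatrix}.
\]
Then $Z_{3j-1}=U(\ell_j)$ and $Z_{3j}=V(\ell_j^{-1})$. Direct multiplication verifies the following form of Whitehead's lemma:
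\[
Z_{3j-2}=\diag(\ell_j,\ell_j^{-1})=U(\ell_j-1)V(1)U(\ell_j^{-1}-1)V(-\ell_j).
\]
Thus, for $0\leq i\leq3m$, we can write $Z_i=U(x_{i1})V(x_{i2})U(x_{i3})V(x_{i4})$ with $x_{ih}\in\RR$. Let $x_h(\delta)=\sum_i\psi_i(\delta)x_{ih}$ and
\[
\widetilde Y(\delta)=U(x_1(\delta))V(x_2(\delta))U(x_3(\delta))V(x_4(\delta)).
\]
This is a matrix polynomial over $\RR$ of degree at most $12m$. It has determinant $1$ and satisfies $\widetilde Y(\delta_i)=Z_i$. Therefore $\widetilde Y-\sum\psi_iZ_i$ is divisible by $\omega$, with a quotient of degree at most $9m-1$. Take the $R_k$ to be the coefficients of the quotient. Then $Y=\widetilde Y$, and so $\det(I-\delta M(Q))=1$ for all $\delta$, by \eqref{comp}.
\end{proof}

\section{Functions that omit two values}\label{omit}

Let $\Hp$ be the open right half plane, let $K=\{z:|z|\leq\frac23\}$ and let
\[
s(z)=\frac{1+z}{1-z}.
\]
In this section all constants, including those implied by the symbol $O$, are absolute.

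The elliptic modular function $\lambda$ is a covering map from the upper half plane onto $\C\setminus\{0,1\}$. It is an analytic function of $e^{\ii\pi\tau}$, with real Taylor coefficients and with leading term $16e^{\ii\pi\tau}$ \cite[Chapter 7]{Ah}. Hence $\Lambda(\xi)=\frac1{16}\lambda(\ii\xi/\pi)$ is a covering map from $\Hp$ onto $\C\setminus\{0,\frac1{16}\}$, and
\begin{equation}\label{Lam}
\Lambda(\xi)=\exp\big(-\xi+\gamma(e^{-\xi})\big),
\end{equation}
where $\gamma$ is analytic on $\D$, real on $(-1,1)$ and zero at $0$.

We say that $\ph\in\hol(\D)$ is \emph{admissible} if it omits the values $0$ and $\frac1{16}$. By Schottky's theorem there is an integer $C_0\geq1$ such that
\begin{equation}\label{schottky}
\ph\text{ admissible and }\ph(\tfrac35)=\tfrac1{32}\quad\Longrightarrow\quad|\ph-\tfrac1{32}|\leq C_0\text{ on }K.
\end{equation}

\begin{lemma}\label{small}
There is a constant $C_1$ with the following property. Let $\ph$ be admissible, let $z_0\in K$ and suppose that $L=\log(1/|\ph(z_0)|)\geq C_1$. Then $\ph=\Lambda\circ F$ for an analytic map $F:\D\to\Hp$ such that
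\begin{enumerate}
\item $F(z_0)$ depends only on $\ph(z_0)$, and $|\im F(z_0)|\leq\pi$;
\item on $K$, both $\re F$ and $\log(1/|\ph|)$ lie between $L/C_1$ and $C_1L$;
\item on $K$, $\ph=\exp(-F+O(e^{-L/C_1}))$ and $\ph'/\ph=-F'\,(1+O(e^{-L/C_1}))$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\zeta\mapsto\zeta e^{\gamma(\zeta)}$ is univalent near $0$. For large $L$ it therefore takes the value $\ph(z_0)$ at a unique small point $\zeta_0$, and $\log(1/|\zeta_0|)=L+O(1)$. Let $F$ be the lifting of $\ph$ through $\Lambda$ for which $-F(z_0)$ is the principal logarithm of $\zeta_0$. By Harnack's inequality the values of $\re F$ at two points of $K$ differ by a factor of at most $25$. The assertions now follow from \eqref{Lam}.
\end{proof}

The next lemma describes near equality in Harnack's inequality at the point $z_1=3-2\sqrt2$, at which $s(z_1)=\sqrt2$.

\begin{lemma}\label{harnack}
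Let $F:\D\to\Hp$ be analytic and let $F(0)=t+\ii\theta$. Then $t/\sqrt2\leq\re F(z_1)\leq\sqrt2\,t$. Moreover, for $\eta\geq0$,
\begin{enumerate}
\item if $\re F(z_1)\geq\sqrt2\,t-\eta$ then $F=ts+\ii\theta+O(\sqrt{t\eta})$ on $K$;
\item if $\re F(z_1)\leq t/\sqrt2+\eta$ then $F=t/s+\ii\theta+O(\sqrt{t\eta})$ on $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Herglotz' theorem there is a positive measure $\nu$ of mass $t$ on the unit circle such that
\[
F(z)=\ii\theta+\int\frac{\zeta+z}{\zeta-z}\,d\nu(\zeta).
\]
Thus $\re F(z_1)=\int\Pi\,d\nu$, where $\Pi(\zeta)=(1-z_1^2)/|\zeta-z_1|^2$. For $|\zeta|=1$ we have
\[
|\zeta-z_1|^2=(1-z_1)^2+z_1|\zeta-1|^2=(1+z_1)^2-z_1|\zeta+1|^2.
\]
Since $\Pi(1)=\sqrt2$ and $\Pi(-1)=1/\sqrt2$, it follows that, for some $c>0$,
\[
\sqrt2-\Pi(\zeta)\geq c|\zeta-1|^2,\qquad\Pi(\zeta)-1/\sqrt2\geq c|\zeta+1|^2.
\]
This proves the first assertion. In case (1) it gives $\int|\zeta-1|^2d\nu\leq\eta/c$, and so $\int|\zeta-1|\,d\nu\leq\sqrt{t\eta/c}$ by the Cauchy--Schwarz inequality. The conclusion follows because $(\zeta+z)/(\zeta-z)=s(z)+O(|\zeta-1|)$ for $z\in K$. Case (2) is the same with $-1$ in place of $1$, since the kernel equals $1/s(z)$ at $\zeta=-1$.
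\end{proof}

\section{A linear system in units}\label{system}

\begin{definition}
A \emph{unit system} consists of two finite lists of affine forms in finitely many unknowns, with coefficients in $\Q[z]$. A \emph{solution} in a ring $\mathcal A$, where $\RR\subset\mathcal A\subset\hol(\D)$, is a choice of the unknowns in $\mathcal A$ that makes each form of the first list zero and each form of the second list a unit of $\mathcal A$.
\end{definition}

We shall impose conditions at five \emph{nodes}, which we label by the value $\sigma$ of $s$. The table gives the point $z_\sigma\in K$ at which $s=\sigma$, and its minimal polynomial $m_\sigma$.
\[
\begin{array}{c|ccccc}
\sigma&1&\sqrt2&1+\ii&2&4\\ \hline
z_\sigma&0&3-2\sqrt2&(1+2\ii)/5&1/3&3/5\\
m_\sigma&z&z^2-6z+1&5z^2-2z+1&3z-1&5z-3
\end{array}
\]
We write $f[\sigma]$ for $f(z_\sigma)$. If $f,g$ are affine forms, the \emph{condition} $f[\sigma]=g[\sigma]$ stands for the equation $f-g=m_\sigma y$, where $y$ is a new unknown. In $\hol(\D)$ this equation implies the stated equality of values. Conversely, if $f,g\in\RR$ take equal values at $z_\sigma$, then $(f-g)/m_\sigma\in\RR$. Indeed the second root of $m_{\sqrt2}$ is outside $\cD$, and $f-g$ vanishes at the second root of $m_{1+\ii}$ whenever it vanishes at the first.

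A family of numbers $(y_\sigma)$, indexed by the nodes, will be called \emph{real data} if $y_\sigma$ is real for $\sigma\neq1+\ii$.

\begin{lemma}\label{interp}
There is an integer $C_2\geq1$ such that any real data $(y_\sigma)$ are the values $f[\sigma]$ of a real polynomial $f$ with $|f|\leq C_2\max|y_\sigma|$ on $\cD$. If $y_{1+\ii}\neq0$ and the other $y_\sigma$ are positive, then the data are also the values of a real polynomial with no zero in $\cD$.
\end{lemma}
\begin{proof}
For the first statement use Lagrange interpolation at the five points $z_\sigma$ and the conjugate of $z_{1+\ii}$. For the second, let $h$ be a real polynomial such that $e^{h[\sigma]}=y_\sigma$ for all $\sigma$. Take a Taylor section of $e^h$ and correct its values at the nodes by the first statement. The resulting polynomials converge to $e^h$ uniformly on $\cD$, and so are eventually free of zeros there.
\end{proof}

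Fix once and for all a rational number $p$ such that
\begin{equation}\label{defp}
|p-\pi|<\frac1{32C_0C_2}.
\end{equation}
Let $\kappa$ be a positive rational number, to be specified in Section \ref{sound}. Our system is assembled from the following parts. Each time a part is used, its unknowns are new ones.

\subsection*{Pairs}
A \emph{pair} $(a,b)$ consists of two unknowns, with the requirement that $a$, $b$ and $b-16a$ be units. Its \emph{quotient} $a/b$ is then admissible.

\subsection*{Small pairs}
The system has one distinguished unknown $r$, with the requirements that $r$ and $1-16r$ be units and that $r[4]=\frac1{32}$. A \emph{small pair} is a pair $(a,b)$ with the conditions
\[
b[2]=1,\qquad a[2]=\kappa\big(r[2]-\tfrac1{32}\big).
\]
Thus the quotients of all small pairs take the same value at the node $2$. We denote this value by $\eps$.

\subsection*{Approximate equations}
Let $f,g$ be affine forms and let $\sigma\in\{1,\sqrt2,1+\ii\}$. The requirement \emph{$f\approx g$ at $\sigma$} consists of two small pairs $(a_1,b_1)$, $(a_2,b_2)$ and the conditions
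\[
b_1[\sigma]=b_2[\sigma]=g[\sigma],\qquad f[\sigma]=g[\sigma]+a_1[\sigma]-a_2[\sigma].
\]
If $\chi_1,\chi_2$ are the quotients of these pairs, then
\begin{equation}\label{approx}
f[\sigma]=g[\sigma]\big(1+\chi_1[\sigma]-\chi_2[\sigma]\big).
\end{equation}

\subsection*{Cells}
A \emph{cell} consists of an unknown $W$, two pairs $(a_u,b)$, $(a_v,b)$ with the same second member, and a third pair $(a_w,b_w)$. Their quotients are denoted by $u,v,w$. The requirements are as follows.
\begin{enumerate}
\item[(C1)] $a_v-a_u=4zW$, \ $a_w[1]=a_u[1]$ and $b_w[1]=b[1]$.
\item[(C2)] For $\sigma=\sqrt2$ and for $\sigma=1+\ii$: \ $b[\sigma]=1$, \ $b_w[\sigma]=a_v[\sigma]$, and $a_u\approx a_w$ at $\sigma$.
\item[(C3)] $b[4]=1$, and a further small pair $(\tilde a,\tilde b)$ satisfies $\tilde b[4]=1$ and $\tilde a[4]=a_v[4]$.
\end{enumerate}
We call $a_u[1]$ the \emph{input} of the cell and $W[1]$ its \emph{output}. By (C1) we have $u[1]=v[1]=w[1]$, and the output is the input multiplied by the \emph{gain}
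\begin{equation}\label{gain}
\hat t=\frac{v'(0)-u'(0)}{4u(0)}.
\end{equation}
For the two nodes in (C2) we have
\begin{equation}\label{prod}
a_u[\sigma]=u[\sigma],\qquad a_w[\sigma]=v[\sigma]w[\sigma].
\end{equation}

\subsection*{The system}
Let $P\in\Z[x_1,\dots,x_k]$ have degree at most $d$, where $d\geq1$. Define a homogeneous polynomial with integer coefficients, in $k+2$ variables $X_0,X_*,X_1,\dots,X_k$, by
\begin{equation}\label{defH}
H(X)=(X_*-X_0)^d\,P\Big(\frac{X_1-X_0}{X_*-X_0},\dots,\frac{X_k-X_0}{X_*-X_0}\Big)=\sum_{|\nu|=d}h_\nu X^\nu.
\end{equation}
The indices $0,*,1,\dots,k$ will be called \emph{colours}, and each cell will be given a colour. The unit system $\Sys(P,\kappa)$ consists of $r$ and the following.
\begin{enumerate}
\item[(S1)] For every monomial $X^\nu=X_{j_1}\cdots X_{j_d}$ of degree $d$ there is a chain of $d$ cells, of colours $j_1,\dots,j_d$. The first has input $1$, and the input of each later cell equals the output of the one before. Let $W_\nu$ denote the unknown $W$ of the last cell.
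\item[(S2)] There are two more cells, of colours $0$ and $*$, each with input $1$. Their outputs satisfy
\[
W_*[1]-W_0[1]=p+\big(r[1]-\tfrac1{32}\big)/C_0.
\]
\item[(S3)] Any two cells of the same colour have the same value $a_u[4]$.
\item[(S4)] If $\nu_0$ is the index of the monomial $X_0^d$, then $W_{\nu_0}+\sum_\nu h_\nu W_\nu\approx W_{\nu_0}$ at the node $1$.
\end{enumerate}
All these conditions are affine, with rational coefficients. The numbers of unknowns and of forms depend only on $k$ and $d$.

\section{From analytic solutions to integers}\label{sound}

\begin{proposition}\label{soundness}
One can compute from $P$ and $d$ a positive rational number $\kappa$ such that, if $\Sys(P,\kappa)$ has a solution in $\hol(\D)$, then $P$ has a zero in $\Z^k$.
\end{proposition}
\begin{proof}
Consider a solution for some $\kappa$. The number $\eps$ is nonzero, being a value of an admissible function, and $|\eps|\leq\kappa C_0$ by \eqref{schottky}. Let $L=\log(1/|\eps|)$. We assume throughout that $L$ exceeds a sufficiently large absolute constant.

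The symbol $\EE$ will denote any quantity of modulus at most $Ce^{-cL}$, where $C,c>0$ are absolute constants that may change from one occurrence to the next. Thus $L\EE=\EE$ and $\sqrt{|\EE|}=\EE$. We write $x\asymp L$ if $x/L$ lies between two positive absolute constants.

By Lemma \ref{small}, the quotient $\chi$ of any small pair satisfies $\log(1/|\chi|)\asymp L$ on $K$. Hence, by \eqref{approx}, each requirement $f\approx g$ at $\sigma$ implies that
\begin{equation}\label{approx2}
f[\sigma]=g[\sigma](1+\EE).
\end{equation}

Consider one cell. We claim that there is an integer $n\asymp L$ such that
\begin{equation}\label{claim}
\hat t=\pi n+\EE\quad\text{and}\quad\log(1/|u[4]|)=4\pi n+\EE.
\end{equation}
By (C3), $v[4]$ is a value of the quotient of a small pair, and so $\log(1/|v[4]|)\asymp L$. By Lemma \ref{small} the same is true of the common value $u[1]=v[1]=w[1]$. Apply Lemma \ref{small} again, with $z_0=0$, to write
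\[
u=\Lambda\circ F,\qquad v=\Lambda\circ G_1,\qquad w=\Lambda\circ G_2,
\]
where
\[
F(0)=G_1(0)=G_2(0)=t+\ii\theta,\qquad t\asymp L,\quad|\theta|\leq\pi.
\]
On $K$ we have $u=e^{-F+\EE}$, and likewise for $v$ and $w$. Hence \eqref{prod} and \eqref{approx2} give
\begin{equation}\label{phase}
G_1[\sigma]+G_2[\sigma]-F[\sigma]\in2\pi\ii\Z+\EE\qquad\text{for }\sigma=\sqrt2,\ 1+\ii.
\end{equation}
Take real parts at $\sigma=\sqrt2$. We obtain
\[
\big(\sqrt2\,t-\re F[\sqrt2]\big)+\sum_{j=1}^2\big(\re G_j[\sqrt2]-t/\sqrt2\big)=\EE.
\]
By Lemma \ref{harnack} the three terms on the left are nonnegative. Each of them is therefore $\EE$, and the same lemma shows that, uniformly on $K$,
\begin{equation}\label{rigid}
F=ts+\ii\theta+\EE,\qquad G_j=t/s+\ii\theta+\EE.
\end{equation}

Now take imaginary parts in \eqref{phase}. At $\sigma=\sqrt2$ we find that $\theta\in2\pi\Z+\EE$, and so $\theta=\EE$. At $\sigma=1+\ii$ we have $2t/\sigma-t\sigma=-2\ii t$, and so $t=\pi n+\EE$ for some integer $n\asymp L$.

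By \eqref{rigid} and Cauchy's estimate, $F'(0)=2t+\EE$ and $G_1'(0)=-2t+\EE$. Since $u(0)=v(0)$, it follows from \eqref{gain} and Lemma \ref{small}(3) that
\[
\hat t=\frac14\Big(\frac{v'(0)}{v(0)}-\frac{u'(0)}{u(0)}\Big)=t+\EE.
\]
Also $\log(1/|u[4]|)=\re F[4]+\EE=4t+\EE$. This proves \eqref{claim}.

We have $u[4]=a_u[4]$ by (C3). Hence (S3) and \eqref{claim} show that all cells of a given colour $j$ have the same integer, say $n_j$. By (S2), \eqref{schottky} and \eqref{defp},
\[
|\pi(n_*-n_0)-\pi|\leq2+|\EE|<\pi,
\]
and so $n_*-n_0=1$.

It remains to use (S4). We have shown that there are absolute constants $C\geq1$, $c>0$ and $L_0\geq1$ with the following property. If $L\geq L_0$ then $n_*-n_0=1$, the error in \eqref{approx2} has modulus at most $Ce^{-cL}$, and every cell of colour $j$ satisfies
\[
|\hat t-\pi n_j|\leq Ce^{-cL},\qquad|\hat t|\leq CL,\qquad|\pi n_j|\leq CL.
\]
Let $\mathbf n=(n_0,n_*,n_1,\dots,n_k)$. Since $W_\nu[1]$ is the product of the gains along its chain,
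\[
|W_\nu[1]-\pi^d\mathbf n^\nu|\leq d(CL)^de^{-cL}.
\]
By (S4), $|\sum h_\nu W_\nu[1]|\leq C(CL)^de^{-cL}$. Therefore
\begin{equation}\label{final}
\pi^d|H(\mathbf n)|\leq\Big(C+d\sum|h_\nu|\Big)(CL)^de^{-cL}.
\end{equation}

The constants $C,c,L_0$ may be taken rational and built into the algorithm. We can then compute an integer $L_1\geq L_0$ such that the right hand side of \eqref{final} is less than $1$ for all $L\geq L_1$. Take $\kappa=3^{-L_1}/C_0$. Every solution now has $L\geq L_1$, and so the integer $H(\mathbf n)$ is zero. By \eqref{defH}, $P(n_1-n_0,\dots,n_k-n_0)=0$.
\end{proof}

\section{From integers to rational solutions}\label{complete}

\begin{proposition}\label{completeness}
If $P$ has a zero in $\Z^k$ then, for every positive rational $\kappa$, the system $\Sys(P,\kappa)$ has a solution in $\RR$.
\end{proposition}
\begin{proof}
Let $(x_1,\dots,x_k)$ be the zero, and put $x_0=0$ and $x_*=1$. For a large integer $n_0$ let
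\[
t_j=\pi(n_0+x_j)\quad\text{for each colour }j,\qquad\eps=e^{-t_0/4}.
\]
Then $H(t_0,t_*,t_1,\dots,t_k)=0$. In this proof limits are taken as $n_0\to\infty$, and implied constants may depend on $P$, $d$ and $x$. We first choose the quotients of all the pairs, and then their second members.

\smallskip\noindent\emph{The functions $u,v,w$.}
Let $f_j=\Lambda(t_js)$. Then $f_j(-z)=\Lambda(t_j/s(z))$. For $\sigma=\sqrt2$ and $\sigma=1+\ii$ we have
\[
\exp(2t_j/\sigma-t_j\sigma)=1,\qquad\re(1/\sigma)\geq\tfrac12;
\]
the first relation for $\sigma=1+\ii$ holds because $t_j\in\pi\Z$.

For $0<\varrho<1$ the function $f_j(\varrho z)$ is analytic near $\cD$ and omits $0$ and $\frac1{16}$ there. Its Taylor sections of high degree therefore omit these values on $\cD$. As $\varrho\to1$ and the degree increases, they approximate $f_j$ as closely as we please on $K$. Let $u_j$ be such a section and let $v_j(z)=u_j(-z)$. These are real polynomials, and they are positive on $[-1,1]$ because $u_j(0)=\Lambda(t_j)>0$. By \eqref{Lam}, if the approximation is close enough, then
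\begin{align}
u_j[\sigma]/v_j[\sigma]^2&=1+O(\eps^2)\qquad(\sigma=\sqrt2,\ 1+\ii),\label{c1}\\
\hat t_j:=\frac{v_j'(0)-u_j'(0)}{4u_j(0)}&=t_j\big(1+O(\eps^2)\big),\label{c2}\\
v_j[4]/\eps&\to e^{-\pi x_j/4}.\label{c3}
\end{align}
In every cell of colour $j$ take $u=u_j$ and $v=w=v_j$.

\smallskip\noindent\emph{The function $r$.}
By \eqref{c2}, $\hat t_*-\hat t_0\to\pi$. In view of \eqref{defp}, for large $n_0$ the numbers $C_0(\hat t_*-\hat t_0-p)$ and $\eps/\kappa$ both have modulus less than $1/(32C_2)$. By Lemma \ref{interp} there is a real polynomial $r$ such that $|r-\frac1{32}|<\frac1{32}$ on $\cD$ and
\[
r[1]-\tfrac1{32}=C_0(\hat t_*-\hat t_0-p),\qquad r[2]-\tfrac1{32}=\eps/\kappa,\qquad r[4]=\tfrac1{32}.
\]
Then $r$ and $1-16r$ are units of $\RR$.

\smallskip\noindent\emph{The cells.}
Prescribe the input of each cell as in (S1) and (S2), using the gains $\hat t_j$. All the inputs are positive. By Lemma \ref{interp} choose real polynomials $b,b_w$, with no zeros in $\cD$, such that
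\begin{gather*}
b[1]=b_w[1]=\text{input}/u[1],\qquad b[4]=1,\\
b[\sigma]=1,\quad b_w[\sigma]=v[\sigma]\qquad(\sigma=\sqrt2,\ 1+\ii).
\end{gather*}
Put $a_u=ub$, $a_v=vb$, $a_w=vb_w$ and $W=(v-u)b/(4z)$. These are polynomials. They satisfy (C1), (S1), (S2), (S3) and all the conditions in (C2) and (C3) that do not involve small pairs.

\smallskip\noindent\emph{The small pair in {\rm(C3)}.}
For each colour $j$ fix a real polynomial with no zero in $\cD$ whose values at the nodes $2$ and $4$ are $1$ and $e^{-\pi x_j/4}$. By \eqref{c3} and Lemma \ref{interp}, a perturbation that tends to $0$ turns it into a real polynomial $h$ with $h[2]=1$ and $h[4]=v_j[4]/\eps$. For large $n_0$ we have $0<|\eps h|<\frac1{16}$ on $\cD$. Take $(\tilde a,\tilde b)=(\eps h,1)$.

\smallskip\noindent\emph{The approximate equations.}
Consider a requirement $f\approx g$ at $\sigma$. In (C2) we have $g[\sigma]=v[\sigma]^2$, and in (S4) we have $g[1]=\hat t_0^{\,d}$. So $g[\sigma]$ is nonzero, and is positive when $\sigma$ is real. The number
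\[
\eta=f[\sigma]/g[\sigma]-1
\]
is real when $\sigma$ is real, and it is $O(\eps^2)$. In (C2) this follows from \eqref{c1}. In (S4) we have $\eta=H(\hat t)/\hat t_0^{\,d}$, and it follows from \eqref{c2}, since $H$ is homogeneous, $H(t)=0$ and the ratios $t_j/t_0$ are bounded.

By Lemma \ref{interp} there is a real polynomial $\chi_1$ such that
\[
\chi_1[2]=\eps,\qquad\chi_1[\sigma]=\eps+\eta,\qquad|\chi_1-\eps|\leq C_2|\eta|\ \text{ on }\cD.
\]
Let $\chi_2$ be the constant $\eps$. For large $n_0$ both functions omit $0$ and $\frac1{16}$ on $\cD$. Choose a real polynomial $b_1=b_2$, with no zero in $\cD$, that takes the value $1$ at the node $2$ and the value $g[\sigma]$ at $\sigma$. Then $(\chi_1b_1,b_1)$ and $(\chi_2b_2,b_2)$ are small pairs with the required properties.

\smallskip
All the conditions now hold. As we noted in Section \ref{system}, the auxiliary unknowns that express the conditions at the nodes then lie in $\RR$.
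\end{proof}

\section{Undecidability}\label{undec}

To apply Sections \ref{quot} and \ref{lift} we must remove the equations from a unit system.

\begin{lemma}\label{elim}
From a unit system with $n$ unknowns and $m$ forms in its second list one can compute forms $\ell_1,\dots,\ell_m$, as in \eqref{forms}, with the following properties.
\begin{enumerate}
\item If the system has a solution in $\RR$, then some $q\in\RR^n$ makes every $\ell_j(q)$ a unit of $\RR$.
\item If some $q\in\hol(\D)^n$ makes every $\ell_j(q)$ free of zeros in $\D$, then the system has a solution in $\hol(\D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Compute the Smith normal form over $\Q[z]$ of the matrix of the equations. After row operations and a change of unknowns, both invertible over $\Q[z]$, the equations read
\[
d_iq_i=g_i\quad(i\leq e),\qquad0=g_i\quad(i>e),
\]
where $d_i,g_i\in\Q[z]$ and $d_i\neq0$. We can decide whether some $g_i$ with $i>e$ is nonzero, and whether some $g_i/d_i$ with $i\leq e$ has a pole in $\cD$. In either event there is no solution in $\RR$, and we take every $\ell_j$ to be the form $z$.

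Otherwise, substitute $q_i=g_i/d_i$ for $i\leq e$ in the forms of the second list. Multiply these forms by the product of the denominators of the fractions $g_i/d_i$, taken in lowest terms. This product is a unit of $\RR$, and so the resulting forms have properties (1) and (2).
\end{proof}

Given $P$, let $\Sys(P)$ be the system $\Sys(P,\kappa)$ with $\kappa$ as in Proposition \ref{soundness}. Let $\ell_1,\dots,\ell_m$ be the forms obtained from it by Lemma \ref{elim}, and let $M(Q)=T_1+T_2QT_3$ be the corresponding matrix \eqref{defT}.

\begin{theorem}\label{equiv}
The following statements are equivalent.
\begin{enumerate}
\item $P$ has a zero in $\Z^k$;
\item $\Sys(P)$ has a solution in $\RR$;
\item some $q\in\RR^n$ makes every $\ell_j(q)$ a unit of $\RR$;
\item for some $Q$ over $\RR$, $M(Q)$ is nilpotent throughout $\cD$;
\item for some $Q$ over $\RR$, $\rho(M(Q))<1$ throughout $\cD$;
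\item for some analytic $Q$, $\rho(M(Q))\leq1$ throughout $\D$;
\item $\Sys(P)$ has a solution in $\hol(\D)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1)$\Rightarrow$(2) is Proposition \ref{completeness}, (2)$\Rightarrow$(3) is Lemma \ref{elim}(1), and (3)$\Rightarrow$(4) is Proposition \ref{lifting}. The implications (4)$\Rightarrow$(5)$\Rightarrow$(6) are trivial. Proposition \ref{descent} and Lemma \ref{elim}(2) give (6)$\Rightarrow$(7), and (7)$\Rightarrow$(1) is Proposition \ref{soundness}.
\end{proof}

We use the theorem of Davis, Putnam, Robinson and Matiyasevich in the following form \cite{Ma}: \emph{there are integers $k,d$ such that no algorithm decides whether a given polynomial in $\Z[x_1,\dots,x_k]$ of degree at most $d$ has a zero in $\Z^k$.} Fix such $k$ and $d$. This fixes the numbers $m$ and $n$ in Theorem \ref{equiv}.

\begin{proof}[Proof of Theorem \ref{main}]
Each step in the construction of $T_1,T_2,T_3$ is effective. The matrix $M(Q)$ has $24m$ rows and columns, and $Q$ has $2$ rows and $n+19m$ columns. The assertions follow from the equivalence of (1), (4), (5) and (6) in Theorem \ref{equiv}.
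\end{proof}

\begin{corollary}
For $\mu$-synthesis with the spectral radius and with data over $\Q[z]$:
\begin{enumerate}
\item no algorithm approximates the optimal value to within a fixed additive error, or to within any finite factor;
\item no computable function of the data bounds, on all solvable instances, the least degree of a solution $Q$.
\end{enumerate}
\end{corollary}
\begin{proof}
In Theorem \ref{main} the optimal value is $0$ or at least $1$, according as $P$ does or does not have an integer zero. Multiplication of $T_1$ and $T_3$ by a constant makes this gap as large as we please. This proves (1).

For each degree, the existence of a solution $Q$ of at most that degree is a first order sentence about the real field, and so is decidable by Tarski's theorem. A computable bound would therefore contradict Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simul}]
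Under the substitution $s=s(z)$, the ring $\RR$ becomes the ring of proper stable real transfer functions. We recall the following criterion \cite[Chapter 5]{Vi}. Write a plant with one output as $\alpha^{-1}\beta$, where the entries of the row $(\alpha,\beta)$ lie in $\RR$ and have no common zero in $\cD$. Write a controller as $xy^{-1}$, where the column $x$ and the scalar $y$ have the same properties. Then the controller stabilizes the plant if and only if $\alpha y+\beta x$ is a unit of $\RR$. In particular, the controllers that stabilize the zero plant are the columns $q\in\RR^n$. Such a controller stabilizes $\alpha^{-1}\beta$ if and only if $\alpha+\beta q$ is a unit.

Suppose that there were an algorithm for simultaneous stabilization. Given $P$, compute the forms $\ell_j=\alpha_j+\beta_jq$. If the coefficients of some $\ell_j$ have a common zero in $\cD$, which is decidable, then statement (3) of Theorem \ref{equiv} fails, and $P$ has no integer zero.

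Otherwise no row $(\alpha_j,\beta_j)$ vanishes at $z=1$. By translating $q$ through a constant rational vector we can arrange that $\alpha_j(1)\neq0$ for all $j$. The plants $\alpha_j^{-1}\beta_j$ are then proper, since $z=1$ corresponds to $s=\infty$. These $m$ plants and the zero plant have a common stabilizing controller if and only if statement (3) of Theorem \ref{equiv} holds. We could thus decide whether $P$ has an integer zero, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{h10}]
For each form $f$ in the second list of $\Sys(P)$ introduce a new unknown $y$ and the equation $fy=1$. After clearing numerical denominators we have a system of polynomial equations over $\Z[z]$. Since $\RR\subset\mathcal A\subset\hol(\D)$, the equivalence of (1), (2) and (7) in Theorem \ref{equiv} shows that this system is solvable in $\mathcal A$ if and only if $P$ has an integer zero.
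\end{proof}

\section{Conclusions}

Passing to the coefficients of $\det(I-AX)$ and then lifting has produced explicit criteria for several small instances of $\mu$. Theorem \ref{main} shows that no method gives an effective criterion in general. The same two steps account for the obstruction. Two control inputs are enough to lift an arbitrary system of affine non-vanishing conditions, and such systems can express arithmetic.

The spectral radius of a given matrix is easy to compute, and it equals the infimum of the norms of the matrices similar to it. The difficulty found here is therefore independent of the cost of evaluating $\mu$, and of the gap between $\mu$ and its upper bound by scaling. It comes from the unrestricted degree of the controller, which allows rational functions to imitate the delay $e^{-ts}$ for arbitrarily large $t$.

The theorem has limits. The matrices $T_2$ and $T_3$ are not square, and the result does not apply to the spectral Nevanlinna--Pick problem treated in \cite{BFT}. The fixed sizes are large, and we have not tried to reduce them. The proof also depends on the hyperbolicity of the disc, and says nothing about Hilbert's tenth problem for entire functions.

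Three questions are left open.

Is $\mu$-synthesis undecidable when $E$ is the space of all diagonal matrices? The nilpotent lifting of Section \ref{lift} relies on the repetition of the scalar $\delta$.

Is there a space $E$ for which the interpolation problem with finitely many prescribed values, as formulated in \cite{ALY}, is undecidable?

Is simultaneous stabilization decidable for plants with one input and one output, and in particular for three such plants?

\end{document}
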